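\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\co}{\mathsf{c}}
\newcommand{\si}{\mathsf{s}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A note on loop-soups and the sharpness of the XY transition in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nearest-neighbour XY model on $\Z^d$ has no intermediate phase when $d\ge4$: its two-point function decays exponentially at all temperatures above the one where spontaneous magnetization appears. For $d\ge5$, we also determine the susceptibility and the magnetization near the critical point up to constants, which gives the mean-field exponents $1$, $1/2$ and $3$. The proofs use a random walk expansion of the model, and combine this with a Cauchy--Schwarz inequality for two copies of the model. No small parameter is needed.
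\end{abstract}

\maketitle

\section{A single phase transition for the XY model}

We start with the model and the classical facts that will be used. On $\Z^d$, we write $|x|$ for the $\ell^1$ norm and $e_1,\dots,e_d$ for the coordinate vectors. We always assume that $d\ge3$.

\medbreak\noindent
{\sc The XY model.} Take a finite graph with vertex set $X$, and non-negative weights $J_{xy}$ on its edges and $h_x$ on its sites. The XY model is the law on $(\R/2\pi\Z)^X$ with density $Z^{-1}e^{H}$ with respect to the uniform probability measure, where
$$H(\theta)=\sum_{xy}J_{xy}\cos(\theta_x-\theta_y)+\sum_xh_x\cos\theta_x .$$
For $k\in\Z^X$, we abbreviate $\la k\ra:=\la\cos k\cdot\theta\ra=\la e^{ik\cdot\theta}\ra$. Ginibre's inequality \cite{Gi}, whose proof reappears in Section 2, says that $\la k\ra$ is non-negative and non-decreasing in all weights.

\medbreak\noindent
{\sc Infinite volume.} Let the graph be a box $\Lambda\subset\Z^d$, with $J\equiv\beta$ and a constant field $h$. Correlations increase as $\Lambda\uparrow\Z^d$. We call $m(\beta,h)$ the limit of $\la\cos\theta_0\ra$, and $g(x)=g_\beta(x)$ the limit of $\la\cos(\theta_0-\theta_x)\ra$ at $h=0$. We set
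$$\chi(\beta):=\sum_xg_\beta(x),\qquad m^*(\beta):=\lim_{h\downarrow0}m(\beta,h),\qquad\beta_c:=\inf\{\beta:m^*(\beta)>0\}.$$
One has $0<\beta_c<\infty$, see \cite{FSS}.

\medbreak\noindent
{\sc The pressure.} The limit $P(\beta,h)$ of $|\Lambda|^{-1}\log Z$ is the same for boxes and for tori. Put $\Phi(\beta,h):=P(\beta,h)-P(\beta,0)$. Let $\Delta(\beta,h)$ be the difference between the infinite-volume values of $\la\cos(\theta_0-\theta_{e_1})\ra$ at field $h$ and at field $0$. Differentiating in a box and passing to the limit gives
\begin{equation}\label{Phi}
\Phi(\beta,h)=\int_0^hm(\beta,h')\,dh',\qquad\Phi(\beta_2,h)-\Phi(\beta_1,h)=d\int_{\beta_1}^{\beta_2}\Delta(\beta,h)\,d\beta .
\end{equation}

\medbreak\noindent
{\sc Two classical estimates.} The Messager--Miracle-Sol\'e inequalities (\cite{MM,He}, see also \cite{EL} for the XY model) imply that
\begin{equation}\label{MMS}
g(x)\le g(y)\quad\text{whenever }|y|\le|x|/d .
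\end{equation}
The infrared bound of \cite{FSS} implies that
\begin{equation}\label{IR}
g_\beta(x)\le C_d\big(m^*(\beta)^2+\beta^{-1}(1+|x|)^{2-d}\big).
\end{equation}
(On a large torus, the zero Fourier mode contributes at most $2m^*(\beta)^2+o(1)$, and the other modes contribute $O(\beta^{-1}r^{2-d})$ to the average correlation in a box of size $r$. Torus correlations dominate those of boxes, and \eqref{MMS} makes the bound pointwise.)

\bigbreak
Here are our two results.

\medbreak\noindent
{\bf The sharpness theorem.} {\sl Let $d\ge4$. For every $\beta<\beta_c$, one has $\chi(\beta)<\infty$, and there exist $c,C>0$ such that $g_\beta(x)\le Ce^{-c|x|}$ for all $x$.}

\medbreak\noindent
{\bf The mean-field theorem.} {\sl Let $d\ge5$. For $0\le\beta<\beta_c$, $0\le t\le1$ and $0<h\le1$,
$$\chi(\beta)\asymp\frac1{\beta_c-\beta},\qquad m^*(\beta_c+t)\asymp t^{1/2},\qquad m(\beta_c+t,h)\asymp t^{1/2}+h^{1/3},$$
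where $\asymp$ means upper and lower bounds with positive constants that depend only on $d$.}

\medbreak
For the Ising model, these statements go back to \cite{ABF} and \cite{Ai,AF}. For the XY model, sharpness is recorded as open in every dimension $d\ge3$ in \cite{DL}. We do not settle the case $d=3$. Note that the dimension has to enter the proof, since the planar model has a whole phase with $m^*=0$ and $\chi=\infty$ \cite{FS}.

The main step is to show that $\Delta\ge cm^2$, so that $\Phi$ satisfies a Riccati inequality in $\beta$. We use a random walk expansion, which is related to the observation of Lupu and Werner \cite{LW} that a free field conditioned on its modulus is a spin model with modified edge-weights, whose currents form a loop-soup conditioned on its occupation field. In Section 3, the expansion shows that the field raises the correlation of two {\em distant} spins by about $m^2$ when $\sum_xg(x)^2<\infty$. Section 2 provides two further inequalities. One brings the two spins next to each other. The other proves that $\sum_xg(x)^2<\infty$ for $\beta<\beta_c$ when $d=4$, which \eqref{IR} just fails to give.

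\section{Two simple inequalities for two copies of the model}

Consider two sets of weights $(J,h)\ge(J',h')\ge0$ on the same finite graph, and use primes for everything related to the second one. For real continuous functions $A,B$ of the angles, define
$$(A,B):=\frac1{ZZ'}\iint A(\alpha)B(\gamma)\,e^{H(\alpha-\gamma)+H'(\alpha+\gamma)}\,d\alpha\,d\gamma .$$
Write $H=\sum_kJ_k\cos k\cdot\theta$, field terms included. The exponent is then
\begin{equation}\label{kernel}
\sum_k(J_k+J'_k)\cos(k\cdot\alpha)\cos(k\cdot\gamma)+(J_k-J_k')\sin(k\cdot\alpha)\sin(k\cdot\gamma).
\end{equation}
Its exponential is a sum of products $f(\alpha)f(\gamma)$ with non-negative coefficients, so the form is symmetric and positive semi-definite.

The map $(\alpha,\gamma)\mapsto(\alpha-\gamma,\alpha+\gamma)$ preserves the uniform measure. Hence $\alpha-\gamma$ and $\alpha+\gamma$ are independent samples of the two models. With $\co_k(\alpha):=\cos k\cdot\alpha$ and $\si_k(\alpha):=\sin k\cdot\alpha$, the product formulas for sines and cosines give
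\begin{equation}\label{gram}
(\co_{a+b},\co_{a-b})=\tfrac12\big(\la a\ra\la b\ra'+\la a\ra'\la b\ra\big),\qquad(\si_a,\si_a)=\tfrac12\big(\la a\ra-\la a\ra'\big).
\end{equation}
Ginibre's inequality is the statement $(\si_a,\si_a)\ge0$. We will also make use of the off-diagonal entries.

\medbreak\noindent
{\bf The ``Wronskian'' lemma.} {\sl For any non-negative weights and any $a,b\in\Z^X$,
\begin{equation}\label{RS}
\la a\ra^2\la b\ra^2\le\la a+b\ra\la a-b\ra .
\end{equation}
Moreover, for any sites $u,v,x,y$, with the notation $g_{xy}=\la\delta_x-\delta_y\ra$,
\begin{equation}\label{W}
(g_{ux}g_{vy}-g_{uy}g_{vx})^2\le2\,\la\delta_u+\delta_v-\delta_x-\delta_y\ra\,\Cov\big(\cos(\theta_u-\theta_v),\cos(\theta_x-\theta_y)\big).
\end{equation}}

\noindent
{\bf Proof.} Take the two sets of weights to be equal, so that $(\co_{a+b},\co_{a-b})=\la a\ra\la b\ra$ and $(\co_k,\co_k)=\la k\ra$. Then \eqref{RS} is the Cauchy--Schwarz inequality.

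Now let $a=\delta_u-\delta_v$, $b=\delta_x-\delta_y$, $k=\delta_u+\delta_v-\delta_x-\delta_y$ and $A=\co_{a-b}-\co_{a+b}$. We find that $(A,\co_k)=g_{ux}g_{vy}-g_{uy}g_{vx}$, while $(A,A)=\la a+b\ra+\la a-b\ra-2\la a\ra\la b\ra$ is twice the covariance in \eqref{W}. We apply Cauchy--Schwarz again. \qed

\medbreak\noindent
{\bf The ``sliding'' lemma.} {\sl Let $\mathcal D(x,y)$ be the amount by which $\la\cos(\theta_x-\theta_y)\ra$ decreases when all fields are set to $0$. Let $\tilde{\mathcal D}$ be the same quantity for the model in which $h_x$ and all the $J_{xz}$ have been replaced by $0$. If $x'$ is a neighbour of $x$ and $y\ne x$, then
$$\mathcal D(x,y)\ge\tfrac12J_{xx'}\exp\Big(-h_x-2\sum_zJ_{xz}\Big)\,\tilde{\mathcal D}(x',y).$$}

\noindent
{\bf Proof.} Take $J'=J$ and $h'=0$, so that $\mathcal D(x,y)=2(\si_{\delta_x-\delta_y},\si_{\delta_x-\delta_y})$. Expand the exponential of those terms of \eqref{kernel} that involve $x$. Every term of this expansion has a non-negative contribution, and we keep only $2J_{xx'}\cos(\alpha_x-\alpha_{x'})\cos(\gamma_x-\gamma_{x'})$. The average of $\sin(\alpha_x-\alpha_y)\cos(\alpha_x-\alpha_{x'})$ over $\alpha_x$ is $\frac12\sin(\alpha_{x'}-\alpha_y)$, and the same holds for $\gamma$. Therefore
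$$ZZ'\,\mathcal D(x,y)\ge\tfrac12J_{xx'}\,\tilde Z\tilde Z'\,\tilde{\mathcal D}(x',y).$$
Finally, $ZZ'\le\exp(h_x+2\sum_zJ_{xz})\tilde Z\tilde Z'$. \qed

\section{Relation to loop-soups with a given occupation field}

We now work in a box $\Lambda$, with $0<h\le1$ and with $\beta$ in a compact interval $I\subset(0,\infty)$. The constants $c,C$ depend on $d$ and $I$. We write $m=m(\beta,h)$, and note that $m\ge ch$ by comparison with $\beta=0$.

For $\tau\in[0,1]^\Lambda$, put $\varphi_x=\sqrt{\tau_x}e^{i\theta_x}$ and consider the XY model with weights
$$J_{xy}=\beta\sqrt{\tau_x\tau_y},\qquad h_x=h\sqrt{\tau_x}.$$
We denote its partition function by $Z_h(\tau)$ and its expectation by $\la\cdot\ra_{\tau,h}$. This is a complex free field conditioned on $|\varphi|^2=\tau$, the two-component version of the construction in \cite{LW}. One can think of $\tau_x$ as the time that the loop-soup has to spend at $x$. Once a path with local time $\ell$ has been traced, what remains is the same model with $\tau-\ell$ in place of $\tau$.

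By Ginibre's inequality, the expectation of any monomial in $\varphi$ and $\bar\varphi$ is non-negative and non-decreasing in $\tau$, $h$ and $\beta$. We set
$$M_x(\tau):=\la\varphi_x\ra_{\tau,h}\le\sqrt{\tau_x}\,m,\qquad D_\tau(x,y):=\la\varphi_x\bar\varphi_y\ra_{\tau,h}-\la\varphi_x\bar\varphi_y\ra_{\tau,0},\qquad\bar g(x):=\sum_{|y-x|\le1}g(y).$$
The next four observations lead to upper and lower bounds on $D_\tau$.

\begin{itemize}
\item {\em Tracing a path.} A path $\omega$ is a nearest-neighbour sequence $x_0,\dots,x_n$ with holding times $t_0,\dots,t_n>0$. We write $|\omega|=n$ for its number of jumps, $\ell(z)$ for the time it spends at $z$, and $|\ell|=\sum_z\ell(z)$. Define
$$d\omega:=(\beta/2)^n\,dt_0\cdots dt_n,\qquad w_{\tau,h}(\omega):=1_{\ell\le\tau}\,\frac{Z_h(\tau-\ell)}{Z_h(\tau)}\le1,\qquad G_{\tau,h}(x,y):=\int_{x\to y}w_{\tau,h}\,d\omega ,$$
where integrals include the sum over sequences. For every polynomial $F$ in $\varphi$ and $\bar\varphi$,
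\begin{equation}\label{BFS}
\la\varphi_xF\ra_{\tau,h}=\sum_y\int_{x\to y}w_{\tau,h}(\omega)\,\Big\la\frac{\partial F}{\partial\bar\varphi_y}+\frac h2F\Big\ra_{\tau-\ell,h}\,d\omega .
\end{equation}
This is the expansion of \cite{BFS}. To prove it, note that for a smooth $f$, the average of $\varphi f$ on the circle $|\varphi|^2=a$ is the integral over $t\in[0,a]$ of the average of $\partial f/\partial\bar\varphi$ on the circle $|\varphi|^2=a-t$ (this is Green's formula). Apply this to $f=Fe^H$, use $\partial H/\partial\bar\varphi_x=\frac\beta2\sum_{y\sim x}\varphi_y+\frac h2$, and iterate. The remainder after $n$ steps is $O((d\beta|\Lambda|)^n/n!)$.

In particular, $G_{\tau,0}(x,y)=\la\varphi_x\bar\varphi_y\ra_{\tau,0}\le g(y-x)$, and
\begin{equation}\label{two}
M_x(\tau)=\frac h2\int_{x\to}w_{\tau,h}\,d\omega,\qquad
\la\varphi_x\bar\varphi_y\ra_{\tau,h}=G_{\tau,h}(x,y)+\frac h2\int_{x\to}w_{\tau,h}\,M_y(\tau-\ell)\,d\omega ,
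\end{equation}
where $x\to$ indicates a free endpoint. Using monotonicity in $\tau$ in \eqref{BFS} also gives the Gaussian inequality
\begin{equation}\label{gauss}
\la\delta_u+\delta_v-\delta_x-\delta_y\ra\le g_{ux}g_{vy}+g_{uy}g_{vx}\qquad(\tau\equiv1,\ h=0).
\end{equation}
In the same way, $\la\varphi_y^2\bar\varphi_x\ra_{\tau,h}\le2M_y\la\varphi_y\bar\varphi_x\ra_{\tau,h}$. On the other hand, \eqref{RS} with $a=\delta_y$ and $b=\delta_x-\delta_y$ gives $M_y^2\la\varphi_y\bar\varphi_x\ra_{\tau,h}^2\le M_x\la\varphi_y^2\bar\varphi_x\ra_{\tau,h}$. Hence
\begin{equation}\label{near}
M_x(\tau)\ge\tfrac12\la\varphi_x\bar\varphi_y\ra_{\tau,h}\,M_y(\tau).
\end{equation}

\item {\em Comparing weights.} We have
\begin{equation}\label{deriv}
\frac{\partial\log Z_h(\tau)}{\partial\tau_x}=\frac1{2\tau_x}\Big(\beta\sum_{y\sim x}\la\varphi_x\bar\varphi_y\ra_{\tau,h}+hM_x(\tau)\Big),
\end{equation}
which is non-decreasing in $h$, in $\beta$, and in $\tau_z$ for $z\ne x$. Integrate along the segment from $\tau-\ell$ to $\tau$. This shows that $w_{\tau,h}(\omega)$ is non-increasing in $h$, in $\beta$, and in $\tau_z$ for every site $z$ that $\omega$ does not visit. Thus $G_{\tau,h}\le G_{\tau,0}$, and \eqref{two} yields
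\begin{equation}\label{upper}
0\le D_\tau(x,y)\le M_x(\tau)M_y(\tau).
\end{equation}
These two bounds hold on any finite graph and for any $h>0$. The same integration shows that $w_{\tau,h}=w_{\tau,0}\,e^{-R}$ with
\begin{equation}\label{R}
R(\omega)=\int_0^1\sum_{x\in\omega}\frac{\ell(x)}{2(\tau_x-s\ell(x))}\Big(\beta\sum_{y\sim x}D_{\tau-s\ell}(x,y)+hM_x(\tau-s\ell)\Big)ds .
\end{equation}

\item {\em Paths that do not meet.} If $\omega$ is cut into $\omega'$ and $\omega''$, then $w_{\tau,h}(\omega)=w_{\tau,h}(\omega')\,w_{\tau-\ell',h}(\omega'')$. Cutting at the first jump to $z$, we get
\begin{equation}\label{visit}
\frac h2\int_{x\to}1_{z\in\omega}\,w_{\tau,h}\,d\omega\le Cm\,U(x,z),\qquad U(x,z):=1_{x=z}+\sum_{|z'-z|\le1}G_{\tau,h}(x,z').
\end{equation}
Note that $U(x,z)\le2\bar g(z-x)$, and that $\sum_zU(x,z)\le Cm/h$ by \eqref{two}.

Suppose that $\tau'\le\tau$ and that $\tau'=\tau$ outside a set $A$. A path that avoids $A$ weighs at least as much for $\tau'$ as for $\tau$. So \eqref{two} and \eqref{visit} give, for some constant $C_1$,
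\begin{equation}\label{deplete}
M_y(\tau')\ge M_y(\tau)-C_1m\sum_{z\in A}\bar g(z-y).
\end{equation}
We apply this with $\tau'=\tau-\ell$ and use \eqref{visit} once more, to obtain
\begin{equation}\label{tree}
\frac h2\int_{x\to}w_{\tau,h}\,M_y(\tau-\ell)\,d\omega\ge M_x(\tau)M_y(\tau)-Cm^2\sum_zU(x,z)\bar g(z-y).
\end{equation}

\item {\em The field kills paths at rate at most $Cm^2$.} Suppose that $\tau$ takes its values in $\{0\}\cup[1/2,1]$. By \eqref{upper} and $h\le Cm$, the bracket in \eqref{R} is at most $Cm^2\sqrt{\tau_x-s\ell(x)}$. Therefore
$$R(\omega)\le Cm^2\sum_x\big(\sqrt{\tau_x}-\sqrt{\tau_x-\ell(x)}\big)\le\mu|\ell|,\qquad\mu:=C'm^2 .$$
Write $1-e^{-\mu|\ell|}=\mu\int_0^{|\ell|}e^{-\mu s}ds$ and cut $\omega$ at time $s$, which turns $ds\,d\omega$ into $d\omega'd\omega''$. This gives
\begin{equation}\label{resolvent}
\begin{split}
G_{\tau,0}(x,y)-G_{\tau,h}(x,y)&\le\mu\sum_z\int_{x\to z}w_{\tau,0}(\omega')\,e^{-\mu|\ell'|}\,G_{\tau-\ell',0}(z,y)\,d\omega'\\
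&\le Cm^2\sum_zG_{\tau,h}(x,z)\,g(z-y).
\end{split}
\end{equation}
\end{itemize}

Combining \eqref{two}, \eqref{tree} and \eqref{resolvent}, we see that for $\tau$ with values in $\{0\}\cup[1/2,1]$,
\begin{equation}\label{lower}
D_\tau(x,y)\ge M_x(\tau)M_y(\tau)-Cm^2\sum_zU(x,z)\,\bar g(z-y).
\end{equation}
If $g$ is square-summable, the last sum is small when $x$ and $y$ are far apart, uniformly in $h$.

\section{Square-summability below the critical point}

The next statement follows directly from \eqref{IR} when $d\ge5$. The point of the proof is that in any dimension, $g_\beta$ can only be close to the infrared bound on many scales if it grows quickly with $\beta$. It would then violate that same bound at a slightly larger $\beta$.

\medbreak\noindent
{\bf The bubble lemma.} {\sl If $d\ge4$ and $\beta<\beta_c$, then $\sum_xg_\beta(x)^2<\infty$.}

\medbreak\noindent
{\bf Proof.} Fix $I=[\beta_1,\beta_2]\subset(0,\beta_c)$. We prove the claim at $\beta_1$. In a box and at zero field, \eqref{W} and \eqref{gauss} imply
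$$\frac{\partial g_{uv}}{\partial\beta}=\sum_{xy}\Cov\big(\cos(\theta_u-\theta_v),\cos(\theta_x-\theta_y)\big)\ge\frac12\sum_{xy}\big(\sqrt{g_{ux}g_{vy}}-\sqrt{g_{uy}g_{vx}}\big)^2 .$$
By Fatou's lemma, the integrated form of this inequality holds in infinite volume.

For $0<\lambda\le1$, put
$$F(a):=e^{-\lambda|a|/2}\sqrt{g(a)},\qquad F_j(a):=e^{-\lambda|a|/2}\sqrt{g(a+e_j)},\qquad X_\lambda:=\|F\|^2=\sum_vg(v)e^{-\lambda|v|},$$
where the norm is that of $\ell^2(\Z^d)$. Take $u=0$ above, multiply by $e^{-\lambda|v|}$ and sum over $v$. For the edge $\{x,x+e_j\}$, use the variables $a=x$ and $b=x-v$, and note that $|v|\le|a|+|b|$. We find that for almost every $\beta$,
$$\frac{dX_\lambda}{d\beta}\ge\frac12\sum_j\sum_{a,b}\big(F(a)F_j(b)-F_j(a)F(b)\big)^2=X_\lambda\sum_j\dist(F_j,\R F)^2 .$$
Let $T_jF=F(\cdot+e_j)$. Since $F_j(a)=e^{\pm\lambda/2}T_jF(a)$, we have $\|F_j-T_jF\|\le\lambda\|F\|$. Since $F$ and $T_jF$ are non-negative and have the same norm, $\dist(T_jF,\R F)^2\ge\frac12\|T_jF-F\|^2$. Hence
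$$\frac{d\log X_\lambda}{d\beta}\ge\frac14\sum_j\|T_jF-F\|^2-d\lambda^2X_\lambda\ge c\sum_a\frac{g(a)e^{-\lambda|a|}}{(1+|a|)^2}-d\lambda^2X_\lambda .$$
The last step is the discrete Hardy inequality $\sum_aF(a)^2/(1+|a|)^2\le C_d\sum_j\|T_jF-F\|^2$, valid on $\ell^2(\Z^d)$ for $d\ge3$, see \cite{RoS}.

Now define $z_n:=4^{-n}X_{2^{-n}}$ and $S_n:=z_0+\dots+z_{n-1}$. These are non-decreasing in $\beta$, and \eqref{IR} gives $z_n\le C$ on $I$. Observe that
$$\sum_{j=0}^{n-1}4^{-j}e^{-2^{-j}|a|}\le e^{-2^{-n}|a|}\sum_{j\ge0}4^{-j}e^{-2^{-j-1}|a|}\le\frac{Ce^{-2^{-n}|a|}}{(1+|a|)^2}.$$
It follows that $d\log z_n/d\beta\ge cS_n-C$ almost everywhere on $I$. We integrate over $I$ and use $z_n(\beta_2)\le C$. With $\kappa=c(\beta_2-\beta_1)$, this shows that $z_n\le Ce^{-\kappa S_n}\le C'e^{-\kappa S_{n+1}}$ at $\beta_1$. So, at $\beta_1$,
$$\sum_nz_n^2\le C'\sum_n(S_{n+1}-S_n)\,e^{-\kappa S_{n+1}}\le C'/\kappa .$$
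The sum of $g$ over $\{|x|<2^{n+1}\}$ is at most $C4^nz_n$. By \eqref{MMS}, we therefore have $g(x)\le C2^{-nd}4^nz_n$ for $|x|\ge2^n$. Summing over dyadic shells gives $\sum_xg(x)^2\le1+C\sum_n2^{n(4-d)}z_n^2<\infty$. \qed

\medbreak
When $d=3$, the same argument gives $\sum_{x\ne0}g(x)^2/|x|<\infty$ for $\beta<\beta_c$. This is not enough to make \eqref{lower} useful, which is why we leave that case open.

\section{The energy in a field, and sharpness}

We now turn \eqref{lower} into a bound for neighbouring sites. Fix an even function $\Gamma\ge0$ on $\Z^d$ with $\sum_x\Gamma(x)^2<\infty$ and $\Gamma(x)=O(|x|^{-2})$. Constants may also depend on $\Gamma$ from here on. The sharpness theorem only needs the case $\tau\equiv1$ and $\sigma=0$ of the next lemma. The general case serves in Section 6.

\medbreak\noindent
{\bf The energy lemma.} {\sl For every sufficiently large integer $r$, there exist an integer $n\ge1$ and $\varepsilon,c_r>0$ such that the following holds. Let $\beta\in I$, $0<h\le1$ and $\sigma\ge0$ satisfy
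\begin{equation}\label{hyp}
\bar g_\beta\le\sigma+\Gamma\qquad\text{and}\qquad\sigma m\le\varepsilon h .
\end{equation}
Let $\tau\in[1/2,1]^\Lambda$, and let $z$ be such that $p=z-re_1$ and $q=z+(n+r)e_1$ lie in $\Lambda$. If $M_p(\tau)\ge m/2$ and $M_q(\tau)\ge m/2$, then
$$D_\tau(z,z-e_1)\ge c_rm^2 .$$}

\noindent
{\bf Proof.} Put $x=z+ne_1$ and $y=z-e_1$. Let $\tau'$ be equal to $0$ on the $n$ sites strictly between $y$ and $x$, and to $\tau$ elsewhere. Using the sliding lemma $n$ times, we get
\begin{equation}\label{slide}
D_\tau(z,y)\ge c^n\,D_{\tau'}(x,y).
\end{equation}

We first bound the main term of \eqref{lower} for $\tau'$. Since $\sigma\le C\varepsilon$, inequality \eqref{deplete} shows that $M_p(\tau')$ and $M_q(\tau')$ are at least $m(1/2-C/r-Cn\varepsilon)$. This exceeds $m/4$ when $r$ is large and $n\varepsilon$ is small. On the segments from $p$ to $y$ and from $x$ to $q$, we have $\tau'\ge1/2$. Comparing with the model on a single segment, we see that the correlation between its two ends is at least $c^r$. By \eqref{near},
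$$M_x(\tau')M_y(\tau')\ge a_rm^2,$$
where $a_r>0$ does not depend on $n$.

For the error term, split $U(x,\cdot)$ into $\min(U(x,\cdot),2\sigma)$ and a remainder, which is at most $2\Gamma(\cdot-x)$. The squared $\ell^2$ norm of the first part is at most $2\sigma\sum_vU(x,v)\le C\varepsilon$. Hence
$$\sum_vU(x,v)\,\bar g(v-y)\le C\varepsilon+C\sqrt\varepsilon+2\sum_v\Gamma(v-x)\Gamma(v-y).$$
The last sum tends to $0$ as $n\to\infty$ because $\Gamma\in\ell^2$. Given $r$, we choose first $n$ large and then $\varepsilon$ small, so that \eqref{lower} gives $D_{\tau'}(x,y)\ge a_rm^2/2$. We conclude with \eqref{slide}. \qed

\medbreak
Fix an admissible $r$, take $\tau\equiv1$ and let $\Lambda\uparrow\Z^d$. The lemma shows that \eqref{hyp} implies $\Delta\ge cm^2\ge c(\Phi/h)^2$. By \eqref{Phi}, the function $\beta\mapsto h^2/\Phi$ then decreases at rate at least $c$, and it remains positive. Thus, if \eqref{hyp} holds for all $\beta\in[\beta_1,\beta_2]\subset I$, then
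\begin{equation}\label{riccati}
\Phi(\beta_1,h)\le\frac{Ch^2}{\beta_2-\beta_1}.
\end{equation}

\medbreak\noindent
{\bf Proof of the sharpness theorem.} Let $I=[\beta_1,\beta_2]\subset(0,\beta_c)$. By the bubble lemma and \eqref{IR}, we can take $\Gamma=\bar g_{\beta_2}$ and $\sigma=0$. So \eqref{riccati} holds for all $h\le1$, and $m(\beta_1,h/2)\le2\Phi(\beta_1,h)/h\le Ch/(\beta_2-\beta_1)$. In a fixed box with $\tau\equiv1$, \eqref{two} shows that $2M_0/h\to\sum_yG_{1,0}(0,y)$ as $h\to0$. Since $M_0\le m$, we obtain
\begin{equation}\label{chi}
\chi(\beta_1)\le\frac C{\beta_2-\beta_1}<\infty .
\end{equation}

The rest is Simon's argument \cite{Si}. Let $B$ be a box centred at $0$. Cutting paths at their first exit from $B$ gives, at $\beta_1$ and for $x\notin B$,
$$g(x)\le\frac{\beta_1}2\sum_{y\in B,\ y'\notin B,\ y\sim y'}g(y)\,g(x-y').$$
By \eqref{chi}, the coefficients $\beta_1g(y)/2$ add up to less than $1$ when $B$ is large. Iterating gives exponential decay. \qed

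\section{Critical exponents in dimensions five and higher}

We now prove the mean-field theorem, in four steps. Let $d\ge5$ and $I=[\beta_c/4,\beta_c+1]$. By \eqref{IR}, the first condition in \eqref{hyp} holds throughout $I$ with
$$\Gamma(x)=C(1+|x|)^{2-d},\qquad\sigma=Cm^*(\beta)^2 .$$
For this choice, $\sum_v\Gamma(v)\Gamma(v+x)\le C(1+|x|)^{4-d}$.

\medbreak\noindent
{\sc The susceptibility.} The constant in \eqref{chi} is now uniform in $\beta_2<\beta_c$. Together with monotonicity in $\beta$, this gives $\chi(\beta)\le C/(\beta_c-\beta)$ for all $\beta<\beta_c$.

For the converse, we claim that for all $\beta\ge0$ and $t,h>0$,
\begin{equation}\label{HL}
\Phi(\beta+t,h)\le\max_{0\le k\le2dt}\Big(\Phi(\beta,h+k)-\frac{k^2}{4dt}\Big).
\end{equation}
Indeed, let $\Phi_L$ be the analogue of $\Phi$ on a torus of side $L$. By \eqref{upper}, $\partial_\beta\Phi_L\le d(\partial_h\Phi_L)^2$. Solve $\dot\eta(s)=-2d\,\partial_h\Phi_L(\beta+s,\eta(s))$ backwards on $[0,t]$ from $\eta(t)=h$, so that $0\le\eta(0)-h\le2dt$. The derivative of $\Phi_L(\beta+s,\eta(s))$ is at most $-\dot\eta(s)^2/(4d)$. Integrating and using Cauchy--Schwarz gives \eqref{HL} for $\Phi_L$. The functions $\Phi_L$ are uniformly Lipschitz, so we can let $L\to\infty$.

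Since $G_{1,h}\le G_{1,0}$, we have $m(\beta,h)\le\chi(\beta)h/2$, and so $\Phi(\beta,h)\le\chi(\beta)h^2/4$. If $t<1/(d\chi(\beta))$, then \eqref{HL} gives $\Phi(\beta+t,h)=O(h^2)$, whence $m^*(\beta+t)=0$. This shows that $\chi(\beta)\ge1/(d(\beta_c-\beta))$.

\medbreak\noindent
{\sc The critical isotherm, from below.} Take $\tau\equiv1$ and $\beta<\beta_c$ in \eqref{resolvent}, sum over $y$ and let $\Lambda\uparrow\Z^d$. We get $\chi\le(2m/h)(1+Cm^2\chi)$. Divide by $\chi$, bound $m$ by $m(\beta_c,h)$ and let $\beta\uparrow\beta_c$. Since $\chi\to\infty$,
\begin{equation}\label{isolow}
m(\beta_c,h)\ge ch^{1/3},\qquad\text{and so}\qquad\Phi(\beta_c,h)\ge ch^{4/3}.
\end{equation}

\medbreak\noindent
{\sc The critical isotherm, from above.} Here we show that the field kills most paths at rate at least $cm^2$. Let $\beta_c/2\le\beta<\beta_c$, so that $\sigma=0$. Take $\tau\equiv1$ and an integer $N\ge2$. All paths start from $0$. Cutting at the $(j+1)$-th jump in \eqref{two} gives
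$$M_0\le\frac h2\int_{|\omega|\le j}w_{1,h}\,d\omega+d\beta m\int_{|\omega|=j}w_{1,h}\,d\omega .$$
Let $\nu$ be the measure $w_{1,0}\,d\omega$ at the smaller parameter $\beta'=\beta(1-1/N)$. Its mass is at most $\chi(\beta')\le CN$. Recall that $w$ is non-increasing in $\beta$, and note that $(\beta/\beta')^{2N}\le16$. Averaging over $N\le j<2N$, we thus obtain
\begin{equation}\label{stop}
M_0\le ChN+\frac{Cm}N\int_{N\le|\omega|<2N}e^{-R(\omega)}\,d\nu ,
\end{equation}
where $R$ is given by \eqref{R} at $\beta$. We discard two kinds of paths.

The first kind consists of those with $|\ell|\le\kappa N$. Their mass is at most $\sum_{j\ge N}(d\beta)^j(\kappa N)^{j+1}/(j+1)!$. We fix $\kappa>0$ small enough for this to be at most $1$ for all $N$.

For the second kind, let $r$ and $n$ be as in the energy lemma. Call a site $z\in\omega$ bad if
$$C_1\sum_{v\in\omega}\big(\Gamma(z-re_1-v)+\Gamma(z+(n+r)e_1-v)\big)>\tfrac14 .$$
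Cut the path at a time that it spends at $z$, and then cut a piece containing $v$ at its first jump to $v$. This gives
$$\int\ell(z)1_{v\in\omega}\,d\nu\le C\chi(\beta')\,\big(\bar g_{\beta'}(v)+\bar g_{\beta'}(z)\big)\,\Gamma(z-v).$$
Summing over $z$ and $v$, we see that the $\nu$-integral of the time spent at bad sites is at most $CN^2r^{4-d}$, with $C$ independent of $r$ and $n$. The second kind consists of the paths that spend more than $\kappa N/2$ at bad sites. By Markov's inequality, their mass is at most $CNr^{4-d}$.

Every remaining path spends at least $\kappa N/2$ at sites $z$ that are not bad. Take $\Lambda$ so large that $M_x(1)\ge3m/4$ for $|x|\le2N+n+r$. By \eqref{deplete}, the energy lemma applies at each such $z$ to $\tau=1-s\ell$, for all $s\in[0,1/2]$. All terms in \eqref{R} are non-negative, so $R(\omega)\ge c_r'm^2N$ for some $c_r'>0$.

We insert these bounds in \eqref{stop} and let $\Lambda\uparrow\Z^d$, to get
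$$m\le ChN+Cm\big(N^{-1}+r^{4-d}+e^{-c_r'm^2N}\big).$$
Choose $r$ large, and then $N=\lceil K/m^2\rceil$ with $K$ large, so that the second term is at most $m/2$. It follows that $m^3\le Ch$, uniformly in $\beta$. For $h>1$, this bound is trivial. By continuity of $\Phi$,
\begin{equation}\label{isoup}
\Phi(\beta_c,h)\le Ch^{4/3}\qquad\text{for all }h>0 .
\end{equation}

\medbreak\noindent
{\sc The ordered phase.} Inequalities \eqref{HL} and \eqref{isoup} give $\Phi(\beta_c+t,h)\le C(h^{4/3}+t^2)$. With $h'=\max(h,t^{3/2})$, we deduce that
$$m(\beta_c+t,h)\le\Phi(\beta_c+t,2h')/h'\le C(t^{1/2}+h^{1/3}).$$

For the lower bound, let $0<t\le1$ and $h=\kappa t^{3/2}$, with a new small constant $\kappa$. By \eqref{isolow}, we can choose $\kappa$ so that \eqref{riccati} is false for $\beta_1=\beta_c$ and $\beta_2=\beta_c+t$. The second condition in \eqref{hyp} must therefore fail at some $\beta\in[\beta_c,\beta_c+t]$. At that point,
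$$\varepsilon\kappa t^{3/2}<Cm^*(\beta)^2\,m(\beta,h)\le Cm^*(\beta_c+t)^2\,t^{1/2}.$$
Hence $m^*(\beta_c+t)\ge ct^{1/2}$. Finally, $m(\beta_c+t,h)$ is at least $m^*(\beta_c+t)$ and at least $m(\beta_c,h)$, which completes the proof. \qed

\bigbreak
We end with some comments on earlier work. Sharpness is known for the Ising model \cite{ABF,DT} and for a wide class of real-valued spins \cite{PV}. For two-component spins in high dimensions, the closest results that we know are those of \cite{BHH} and \cite{DMPS}, on the two-point function of weakly coupled or spread-out models. They rely on a small parameter, and they work up to the point where the susceptibility diverges. The sharpness theorem identifies that point with $\beta_c$ for the nearest-neighbour XY model.

Several ingredients above are old. The picture of paths that use up a prescribed occupation field also appears in \cite{LW}, where it is related to the work of Sabot and Tarr\`es \cite{ST}. Formula \eqref{BFS} and its use for Gaussian inequalities come from \cite{BFS}, and \eqref{tree} is a tree-diagram bound in the manner of \cite{Ai,Fr}. The upper bound on $\partial_\beta\Phi$ and its integration along characteristics follow the pattern of \cite{ABF,AF}. Moving two points apart at a bounded cost, so that a convergent diagram becomes small, is a device from percolation, see \cite{BA}.

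The variables $\alpha$ and $\gamma$ are Ginibre's, and they were exploited further in \cite{MMP}. Inequality \eqref{RS} is the XY analogue of an inequality of Regev and Stephens-Davidowitz \cite{RSD}, who prove it by applying Cauchy--Schwarz to a doubled lattice. Lower bounds of the type \eqref{near} appear in \cite{EL}. We have not seen \eqref{W} or its use with Hardy's inequality before.

\end{document}
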